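\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
\nc{\cA}{\mathcal A}\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}
\nc{\cH}{\mathcal H}\nc{\cI}{\mathcal I}\nc{\cJ}{\mathcal J}
\nc{\cK}{\mathcal K}\nc{\cO}{\mathcal O}\nc{\cR}{\mathcal R}
\nc{\cW}{\mathcal W}
\nc{\bB}{\mathbf B}\nc{\bG}{\mathbf G}\nc{\bM}{\mathbf M}
\nc{\bP}{\mathbf P}\nc{\bX}{\mathbf X}
\nc{\MM}{\mathbb M}\nc{\WW}{\mathbb W}\nc{\CC}{\mathbb C}
\nc{\fg}{\mathfrak g}\nc{\fN}{\mathfrak N}\nc{\fU}{\mathfrak U}
\nc{\sO}{\mathsf O}\nc{\sU}{\mathsf U}
\nc{\Fl}{\mathcal Fl}\nc{\tFl}{\widetilde{\mathcal Fl}}
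\nc{\tW}{\widetilde W}
\nc{\Gr}{\on{Gr}}\nc{\Av}{\on{Av}}\nc{\oblv}{\on{oblv}}
\nc{\ind}{\on{ind}}\nc{\Ind}{\on{Ind}}\nc{\Rep}{\on{Rep}}
\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}\nc{\Ext}{\on{Ext}}
\nc{\End}{\on{End}}\nc{\IC}{\on{IC}}\nc{\Lie}{\on{Lie}}
\nc{\hgt}{\on{ht}}\nc{\ch}{\on{ch}}
\nc{\KM}{\widehat{\mathfrak g}_\kappa\text{-mod}}
\nc{\si}{\frac{\infty}{2}}
\nc{\iso}{\xrightarrow{\sim}}

\begin{document}
\title[Parabolic semi-infinite sheaves and representations]{Parabolic semi-infinite sheaves, mixed quantum groups and modular category $\mathcal O$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply-connected group and $P$ any parabolic subgroup. We identify the parabolic semi-infinite category of sheaves on the enhanced affine flag variety of $G$, with its t-structure, with a principal block of representations. In characteristic zero these are representations of the mixed quantum group attached to $P$, as conjectured by Dhillon and Lysenko. In characteristic $p$ larger than the Coxeter number, two primes excepted, they are $(\check{\mathfrak g},\check P)$-modules, as conjectured by Riche and Situ. We also prove a parahoric Kazhdan--Lusztig equivalence for every $P$ and all blocks, at sufficiently negative integral levels. All three results follow from a rigidity theorem: any equivalence for the Borel subgroup that matches standard objects induces one for every parabolic.
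\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\ssec{Some context}

\sssec{} Lusztig and Feigin--Frenkel predicted that perverse sheaves on semi-infinite orbits of a loop group should describe representations of quantum groups at roots of unity and of Lie algebras in positive characteristic \cite{LuICM, FF}. A workable definition of such sheaves was given by Gaitsgory \cite{G1}. Dhillon and Lysenko \cite{DL} extended it to an arbitrary parabolic $P=M\cdot U(P)$ of a reductive group $G$. They study sheaves equivariant under
$$
H=M(\cO)U(P)(F),\qquad \cO=k[[t]],\quad F=k((t)).
$$
The theory with modular coefficients is developed in \cite{ADR, RS}.

\sssec{} Two conjectures describe this category on the enhanced affine flag variety $\tFl=G(F)/\mathring I$.

For coefficients of characteristic zero, Dhillon and Lysenko conjecture a t-exact equivalence between $Shv(\tFl)^H$ and the principal block of a mixed quantum group, which has divided powers exactly along $P$. It should respect the highest weight structures and turn the pullback from the affine Grassmannian into a Frobenius functor (\cite{DL}, 1.3.3--1.3.6).

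For coefficients of characteristic $p$, Riche and Situ conjecture a t-exact equivalence with the principal block of $(\check\fg,\check P)$-modules (\cite{RS}, 1.4). The case $P=B$ of this conjecture goes back to \cite{ADR}.

\sssec{} The available results concern the two extreme parabolics. For $P=G$ the quantum statement is due to Arkhipov--Bezrukavnikov--Ginzburg \cite{ABG}, and the modular one is the Finkelberg--Mirkovi\'c conjecture, proved by Bezrukavnikov--Riche \cite{BR}. For $P=B$ the quantum statement follows from the theorem of Chen--Fu \cite{CF} and localization, as observed in \cite{DL}; versions at odd roots of unity are due to Losev \cite{Lo2} and Situ \cite{Si}. For $P=B$ in characteristic $p$, a derived equivalence results from \cite{BR} and \cite{Lo1}.

We know of no earlier proof for an intermediate parabolic. Two related works are announced in \cite{RS}: an abelian version of the modular conjecture by Fiebig--Gruber--Situ, and a monoidal description of the heart on the affine Grassmannian by Achar--Dhillon--Riche--Situ.

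\ssec{What is done in this paper?}

\sssec{}\label{s:cases} Let $G$ be almost simple and simply-connected, with Coxeter number $h$ and lacing number $d$. Let $\check G$ be its Langlands dual over the coefficient field $e$. We treat two cases in parallel.
\begin{itemize}
\item[(Q)] Here $k=e=\CC$. Fix an integer $r>\max(h,3)$. Let $\kappa$ be the level lying $r$ below the critical one, and $q$ the corresponding primitive root of unity of order $2dr$.\footnote{Divisibility of the order by $2d$ makes the quantum Frobenius take values in $\check G$. By Galois conjugation, Theorem~\ref{Thm_main} holds for every primitive root of this order.}
\item[(M)] Here $e=\overline{\mathbb F}_p$ with $p>h$, where $p\ne 19$ in type $E_7$ and $p\neq 31$ in type $E_8$. The field $k$ is an algebraic closure of a finite field of characteristic different from $p$.
\end{itemize}
Let $\sO_P$ be the category of finitely generated $P$-integrable modules over the mixed quantum group in case (Q), and of finitely generated $(\check\fg,\check P)$-modules in case (M), cf. Section~\ref{s:def}. Set $\cR_P=\Ind D^b(\sO_P)$, and write $\cR_{P,\circ}$ for its principal block. In case (Q), $\cR_P$ is the category $\Rep_q(\fg,P)$ of \cite{DL}.

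\begin{Thm}\label{Thm_main}
In both cases, the following holds for every standard parabolic $P$.

\noindent i) There is a t-exact equivalence of $\on{DG}$-categories
$$
Shv(\tFl)^H\iso \cR_{P,\circ}.
$$
It sends the standard object of the orbit labelled by $y$ to the parabolic Verma module of highest weight $y\cdot(-2\rho)$.

\noindent ii) For $P\subset P'$, restriction of modules corresponds on the hearts to the functor forgetting $I_{P'}$-equivariance to $I_P$-equivariance, under the equivalences (\ref{eq:Raskin}).

\noindent iii) The pullback from the affine Grassmannian is t-exact. It identifies $Shv(\Gr)^{H,\heartsuit}$ with the abelian category $\Rep(\check P)$, embedded in $\cR_{P,\circ}^\heartsuit$ by Frobenius.
\end{Thm}

This proves the conjecture of Dhillon--Lysenko, and that of Riche--Situ for the primes in (M). The group $\check P^-$ appears in \cite{DL} in place of $\check P$; this is a matter of conventions.

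The next result covers all blocks, including singular ones. Write $\WW_\mu$ for the Wakimoto modules of \cite{G2}.

\begin{Thm}\label{Thm_KL}
In case (Q), for every $P$ there is an equivalence
$$
\KM^{I_P}\iso \Rep_q(\fg,P).
$$
For $M$-dominant $\mu$ it sends $\Av_!\WW_\mu$ to the parabolic Verma module of highest weight $\mu$. For $P=G$ it is t-exact.
\end{Thm}

Theorem~\ref{Thm_KL} interpolates between the equivalence of Chen--Fu and that of Kazhdan--Lusztig \cite{KL}. For $P=G$ it shows that the Chen--Fu equivalence induces a t-exact equivalence of spherical categories, as expected in (\cite{CF}, 1.2).

\sssec{Rigidity} The Borel equivalences in cases (Q) and (M) have unrelated origins, and \cite{CF} leaves open how the first one interacts with Hecke functors. Our main observation, Theorem~\ref{Thm_rigid}, is that no such information is needed. It suffices to know where the standard objects go.

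The reason is that a dual Weyl module can be recognized, among modules over a Borel subgroup, from its character and the weights of its highest weight vectors (Lemma~\ref{Lm_Weyl}). Both can be read off from the standard objects. We compute them for the costandard $I_P$-equivariant sheaves. This forces any Borel equivalence to carry $I_P$-equivariant objects to $P$-integrable ones, and Kempf vanishing then takes care of the higher $\Ext$ groups.

\sssec{} Detecting the semi-infinite t-structure by convolution with Wakimoto sheaves is an idea of \cite{FG, BL}. The t-exactness of the forgetful functor in Theorem~\ref{Thm_main} ii) is proved geometrically in \cite{RS}. We do not use that result.

We do not prove the conjectures on factorization modules in (\cite{DL}, 1.3.7--1.3.9). Nor do we treat monoidal structures, compare Theorem~\ref{Thm_main} iii) with the coherent description in \cite{DL}, or show that our functor for $P=G$ is the one of \cite{KL}.

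\ssec{Conventions and notations}

\sssec{} We keep the notations of \cite{DL}. Thus $T\subset B\subset P$, the lattice of coweights is $\Lambda$, and $\alpha_i,\check\alpha_i$ ($i\in\cI$) are the simple coroots and roots. The subset $\cI_M\subset\cI$ corresponds to $M$, and $w_0^M$ is the longest element of $W_M$. The coweights orthogonal to the roots of $M$ form $\Lambda_{M,ab}$, and the dominant ones among them form $\Lambda^+_{M,ab}$. We call $\lambda\in\Lambda^+_{M,ab}$ \emph{deep} if $\langle\lambda,\check\alpha_j\rangle$ is large for all $j\notin\cI_M$.

Let $I\subset I_P\subset G(\cO)$ be the preimages of $B\subset P$, and $\mathring I$ the prounipotent radical of $I$. Set $\Fl=G(F)/I$ and $\Gr=G(F)/G(\cO)$. Iterated extensions in a triangulated category are always finite.

\sssec{} The group $\tW=W\ltimes\Lambda$ acts on $\Lambda_{\mathbb R}$, with $t^\lambda$ the translation by $\lambda$. Its simple reflections are those in the walls of the alcove
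$$
A_0=\{x\mid -1<\langle x,\check\alpha\rangle<0\ \text{for all positive roots }\check\alpha\}.
$$
Call $y\in\tW$ \emph{dominant} (resp., \emph{antidominant}) if all $\check\alpha_i$ are positive (resp., negative) on $yA_0$. Let $\tW_M^+$ be the set of $y$ such that $\check\alpha_i$ is positive on $yA_0$ for $i\in\cI_M$. These are the maximal elements of the cosets $W_My$. A finite subset of $\tW_M^+$ becomes dominant after left multiplication by $t^\lambda$ with $\lambda\in\Lambda^+_{M,ab}$ deep.

Set $\ell^{\si}(t^\lambda w)=\langle\lambda,2\check\rho\rangle+\ell(w)$ for $w\in W$. This agrees with $\ell$ on dominant elements. For a simple reflection $s$, write $y\prec ys$ if $ysA_0$ lies on the positive side of the wall separating it from $yA_0$.

\sssec{} In case (Q), let $\bX$ be the weight lattice of $G$ and $\beta_i=\check\alpha_i$. Let $\phi:\Lambda\to\bX$ be given by $r$ times the minimal invariant form. In case (M), let $\bG$ be the simply-connected group whose Frobenius twist covers $\check G$. Let $\bX$ be its weight lattice, $\beta_i=\alpha_i$, and $\phi$ the multiplication by $p$.

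In both cases $\phi(\alpha_i)=\ell_i\beta_i$ for some integers $\ell_i>1$. With $\rho\in\bX$ the sum of the fundamental weights, $\tW$ acts on $\bX$ by
$$
t^\lambda w\cdot\mu=w(\mu+\rho)-\rho+\phi(\lambda).
$$
One has $-\rho\in\phi(A_0)$. The \emph{principal} orbit is $\tW\cdot 0=\tW\cdot(-2\rho)$.

Write $\nu\le\mu$ if $\mu-\nu$ is a sum of simple roots $\beta_i$. The \emph{height} of a weight is
$$
\hgt(\mu)=\langle\phi^{-1}\mu,\,2\check\rho-2\check\rho_M\rangle.
$$
It vanishes on $\beta_i$ for $i\in\cI_M$ and is positive on the other simple roots. For a module $V$, let $V^a$ be the sum of its weight spaces of height $a$.

\section{Parabolic mixed categories}

\ssec{Definition and first properties}\label{s:def}

\sssec{} In case (Q) let $R$ be the local ring of $\CC[v^{\pm1}]$ at $v=q$. In Lusztig's modified quantum group with weight lattice $\bX$, consider the $R$-subalgebra generated by the weight idempotents and their products with
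$$
E_i^{(n)}\ (i\in\cI),\qquad F_i^{(n)}\ (i\in\cI_M),\qquad F_j\ (j\notin\cI_M).
$$
Let $\fU_P$ be its specialization at $v=q$. In case (M) let $\bP\subset\bG$ be the parabolic corresponding to $P$, and $\fU_P=U(\Lie\bG)\otimes_{U(\Lie\bP)}\on{Dist}(\bP)$. It has analogous generators. All modules are weight modules.

In both cases we have the usual divided power algebras $\sU(\bB_M)$, $\sU(\bB)$, $\sU(\bM)$, $\sU(\bP)$, where $\bB$ carries the positive roots. A $\bP$-module is a locally finite $\sU(\bP)$-module, and similarly for the others. Let $\fU_B(\bP)$ (resp., $\fU_B(\bM)$) be the subalgebra of $\fU_B$ generated by $\sU(\bB)$ (resp., $\sU(\bB_M)$) and the $F_i$, $i\in\cI_M$.

\sssec{} Let $\fN$ be spanned by the ordered monomials, without divided powers, in the root vectors $F_\beta$ for the positive roots $\beta$ outside $\bM$. In case (Q) we use a reduced expression of $w_0$ beginning with $w_0^M$. Then $\fN$ is an algebra and an iterated Ore extension of $e$ \cite{DKP}. So it is Noetherian of finite global dimension. Multiplication gives bijections
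\begin{equation}\label{eq:PBW}
\fN\otimes\sU(\bP)\iso\fU_P,\qquad \fN\otimes\fU_B(\bP)\iso\fU_B .
\end{equation}
This follows from the PBW theorem, given that in case (Q) the $R$-form of $\fN$ is stable under $\on{ad}F_i^{(n)}$ for $i\in\cI_M$. To see the stability, note that this form is generated by the iterated $q$-commutators of one $F_j$, $j\notin\cI_M$, with the $F_i$, $i\in\cI_M$. These generators span the same lattice as in Lusztig's form, and that lattice is stable.

\sssec{} Let $\sO_P$ be the category of finitely generated $\fU_P$-modules that are locally finite over $\sU(\bP)$. By (\ref{eq:PBW}) they are finitely generated over $\fN$. So $\sO_P$ is a Noetherian abelian category, and there is a restriction functor $\sO_P\to\sO_B$. We regard $D^b(\sO_P)$ as a full subcategory of $D(\Ind\sO_P)$.

For a $\fU_B(\bM)$-module $V$ set
$$
\ind V=\fU_B\otimes_{\fU_B(\bP)}V\simeq\fN\otimes V.
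$$
This functor is exact. If $V$ is a finite-dimensional $\bM$-module, then $\ind V=\fU_P\otimes_{\sU(\bP)}V$ lies in $\sO_P$. For $M$-dominant $\mu$ let $V_\mu$ and $V_\mu^\vee$ be the Weyl and dual Weyl modules of $\bM$. The parabolic Verma module is $Z^P_\mu=\ind V_\mu$.

\sssec{}\label{s:Kempf} We use two standard consequences of Kempf's vanishing theorem and the tensor identity, cf. (\cite{J}, II.4) in case (M) and \cite{APW, RH} in case (Q).
\begin{itemize}
\item Restriction from $\bM$ to $\bB_M$ is bijective on $\Ext^n$ for all $n\geq 0$.
\item For a $\bP$-module $V$ and $M$-dominant $\mu$, restriction gives $\Ext^n_{\bP}(V_\mu,V)\iso\Ext^n_{\bB}(e_\mu,V)$.
\end{itemize}
Since induction is exact, for $V\in\sO_P$ we get
\begin{equation}\label{eq:Kempf}
\Ext^n_{\sO_P}(Z^P_\mu,V)\iso\Ext^n_{\sO_B}(Z^B_\mu,V).
\end{equation}
For any $\mu$ and $V\in\sO_B$, the right-hand side is $\Ext^n_{\bB}(e_\mu,V)$. It vanishes unless $\mu\le\nu$ for some weight $\nu$ of $V$.

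\ssec{Recognizing integrable modules}

\begin{Lm}\label{Lm_F}
Let $V$ be a finite-dimensional $\fU_B(\bM)$-module whose restriction to $\bB_M$ extends to $\bM$. Then $\fU_B(\bM)$ acts on $V$ through this extension.
\end{Lm}
\begin{proof}
For $i\in\cI_M$ let $F_i'$ be the operator coming from the $\bM$-action. The operators $F_i$ and $F'_i$ satisfy the same commutation relations with $E_j^{(n)}$, $j\in\cI_M$. So their difference commutes with all these $E_j^{(n)}$. It is therefore a highest weight vector in the $\bM$-module $\End(V)$; in case (Q) use the coproduct $E\mapsto E\otimes K+1\otimes E$. Its weight $-\beta_i$ is not $M$-dominant, so it vanishes.
\end{proof}

\begin{Lm}\label{Lm_Serre}
The functor $\sO_P\to\sO_B$ is fully faithful. Its essential image is closed under kernels, cokernels and extensions.
\end{Lm}
\begin{proof}
By Section~\ref{s:Kempf}, a $\bB_M$-linear map between $\bM$-modules is $\bM$-linear. This gives full faithfulness. By the same section, it remains to show that $V\in\sO_B$ comes from $\sO_P$ as soon as its restriction to $\bB_M$ extends to $\bM$.

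Each $V^a$ is finite-dimensional, since its character is $W_M$-invariant and bounded above. So Lemma~\ref{Lm_F} applies to it. Consider the action map
$$
\sU(\bP)\otimes_{\sU(\bM)}V=\sU(\bB)\otimes_{\sU(\bB_M)}V\to V.
$$
The source is a union of submodules that are finite-dimensional in each height, hence an $\bM$-module. The map is $\bB_M$-linear, hence $\bM$-linear. So its kernel is a $\sU(\bP)$-submodule, and $V$ is a $\bP$-module. The same argument applies to
$$
\fU_P\otimes_{\sU(\bP)}V=\fU_B\otimes_{\fU_B(\bP)}V\to V,
$$
where the equality comes from (\ref{eq:PBW}). It shows that $V$ is a $\fU_P$-module.
\end{proof}

\begin{Lm}\label{Lm_Weyl}
Let $\mu$ be $M$-dominant and $V$ a $\fU_B(\bM)$-module with the same character as $V_\mu$. Assume that all highest weight vectors of $V$ have weight $\mu$. Then $V\simeq V_\mu^\vee$.
\end{Lm}
\begin{proof}
The $\bB_M$-socle of $V$ is the line of weight $\mu$. So the $\bB_M$-module $V^*$ is generated by a vector $\xi$ of weight $-\mu$. For $i\in\cI_M$ and $n>\langle\mu,\beta_i^\vee\rangle$ one has $E_i^{(n)}\xi=0$, because $-\mu+n\beta_i$ is not a weight of $V^*$. These are defining relations, over $\sU(\bB_M)$, of the Weyl module $(V_\mu^\vee)^*$ of lowest weight $-\mu$ (\cite{Lu}, 14.3.2 and 14.4.11). Comparing dimensions, we get $V\simeq V_\mu^\vee$ as $\bB_M$-modules. Now apply Lemma~\ref{Lm_F}.
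\end{proof}

\ssec{Generators}

Say that a class of modules has the \emph{two-out-of-three property} if, whenever it contains two terms of a short exact sequence, it contains the third.

\begin{Lm}\label{Lm_gen}
i) Every $V\in\sO_P$ is an iterated extension in $D^b(\sO_P)$ of objects $Z^P_\mu[n]$ with $n\ge0$.

\noindent ii) A class of objects of $\sO_P$ with the two-out-of-three property that contains all $\ind V_\mu^\vee$ is the whole of $\sO_P$.
\end{Lm}
\begin{proof}
Resolve $V$ by modules $\fU_P\otimes_{\sU(\bP)}V'$ with $V'$ a finite-dimensional $\bP$-module. They are free over $\fN$. A high enough syzygy is projective over $\fN$ and graded by height, hence free. So $V$ has a finite left resolution by $\fN$-free objects of $\sO_P$.

If $K\ne 0$ is such an object and $a$ its top height, then $\ind K^a\to K$ is injective with $\fN$-free cokernel of smaller rank. So $K$ has a finite filtration by modules $\ind L$, with $L$ a simple $\bM$-module.

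Both claims are thus reduced to the modules $\ind L$. For these, use induction on the highest weight $\mu$ of $L$: the kernel of $V_\mu\to L$ and the cokernel of $L\to V_\mu^\vee$ have composition factors of smaller highest weight.
\end{proof}

\sssec{}\label{s:tstr} By Lemma~\ref{Lm_gen} i), $\cR_P=\Ind D^b(\sO_P)$ is the ind-completion of the triangulated envelope of the parabolic Verma modules, which is the definition used in \cite{DL}. Its t-structure has heart $\Ind\sO_P$. Its connective part is generated by the $Z_\mu^P$ under colimits and extensions.

\sssec{Blocks} By the linkage principle, $\sO_B$ is a direct sum of categories $\sO_{B,\Omega}$ indexed by the $\tW$-orbits $\Omega\subset\bX$, with $Z^B_\mu\in\sO_{B,\Omega}$ for $\mu\in\Omega$. In case (M) this comes from the Harish-Chandra center and the grading by weights modulo roots. For case (Q) see Section~\ref{s:Q}.

By Lemma~\ref{Lm_Serre}, $\sO_P$ is the direct sum of the categories $\sO_{P,\Omega}=\sO_P\cap\sO_{B,\Omega}$. The modules $Z^P_\mu$ and $\ind V^\vee_\mu$ are indecomposable of highest weight $\mu$, so they lie in the summand indexed by $\tW\cdot\mu$. The subscript $\circ$ refers to the principal orbit.

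\section{Parabolic semi-infinite category of sheaves}

\ssec{Finite-dimensional counterpart}

\sssec{} Let $\cK_P\subset Shv(\Fl)^{I_P}$ be the category of constructible objects, with the usual perverse t-structure. Then $\cH=\cK_B$ is the affine Hecke category. The functor $\oblv:\cK_P\to\cH$ is t-exact and conservative. Let $\Av_!$ be its left adjoint.

For $y\in\tW_M^+$ let $j^P_{y,!},j^P_{y,*}\in\cK_P$ be the standard and costandard perverse sheaves of the orbit through $y$. We omit the superscript if $P=B$. Stabilizers are connected, so any $K\in\cK_P$ is an iterated extension of shifts of those $j^P_{y,!}$ for which its stalk at $y$ is nonzero. If $K\in{}^p\cK_P^{\le0}$, only shifts $[n]$ with $n\ge0$ occur. The dual statement holds for $j^P_{y,*}$.

Let $\IC_M\in\cH$ be the $\IC$-sheaf of $I_P/I$. For $y\in\tW_M^+$ and $v\in W_M$ one has
\begin{gather}
\Av_!j_{vy,!}\simeq j^P_{y,!}[\ell(v)],\qquad \Av_!j_{w_0^My,*}\simeq j^P_{y,*}[\ell(w_0^M)],\label{eq:Av}\\
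\oblv j^P_{y,*}\simeq\IC_M*j_{w_0^My,*},\qquad \oblv\Av_!K\simeq\IC_M*K[\ell(w_0^M)].\label{eq:oblv}
\end{gather}
Moreover,
\begin{equation}\label{eq:filt}
\oblv j^P_{y,*}\ \text{ has a filtration with subquotients }\ j_{vy,*}[-\ell(v)],\ v\in W_M.
\end{equation}

\sssec{Wakimoto sheaves}\label{s:Wak} The following facts are due to Mirkovi\'c and Arkhipov--Bezrukavnikov \cite{AB}, and their proofs do not depend on the coefficients. The object $j_{y,!}$ is invertible, with inverse $j_{y^{-1},*}$. Convolution on either side with $j_{y,!}$ is left t-exact, and with $j_{y,*}$ it is right t-exact.

Let $\lambda\mapsto\cW_\lambda$ be the monoidal extension to $\Lambda$ of the assignment $\lambda\mapsto j_{t^\lambda,!}$, $\lambda\in\Lambda^+$. For $y=t^\lambda w$ with $w\in W$ set $\cW_y=\cW_\lambda*j_{w,!}$. Then:
\begin{itemize}
\item[(W1)] $\cW_y$ is perverse, and $\cW_\lambda*\cW_y\simeq\cW_{t^\lambda y}$;
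\item[(W2)] $\cW_{ys}\simeq\cW_y*j_{s,!}$ if $y\prec ys$, and $\cW_{ys}\simeq\cW_y*j_{s,*}$ otherwise;
\item[(W3)] $\cW_y\simeq j_{y,!}$ for $y$ dominant, and $\cW_y\simeq j_{y,*}$ for $y$ antidominant.
\end{itemize}
Here (W2) follows by translating $y$ into the dominant cone. The second half of (W3) follows from (W2) along a minimal gallery.

Both $j_{s,!}$ and $j_{s,*}$ have two composition factors, the $\IC$-sheaf of $s$ and the unit. So in the Grothendieck group of $\cH$,
\begin{equation}\label{eq:K}
[j_{y,!}]=[j_{y,*}]=[\cW_y].
\end{equation}

For $\lambda\in\Lambda_{M,ab}$, the object $\cW_\lambda$ has an invertible $I_P$-biequivariant counterpart, whose action commutes with $\oblv$ (\cite{DL}, Lemma~3.1.5), hence with $\Av_!$. We denote this action by $\cW_\lambda*$ as well.

\ssec{Four lemmas}

\begin{Lm}\label{Lm_supp}
Any $K\in\cK_P$ is an iterated extension of shifts of objects $\Av_!\cW_y$, $y\in\tW_M^+$. If $\cW_\lambda*K\in{}^p\cK_P^{\le0}$ for all deep $\lambda\in\Lambda^+_{M,ab}$, then only shifts $[n]$ with $n\ge0$ are needed.
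\end{Lm}
\begin{proof}
We argue as in (\cite{AB}, Lemma~15). For $u\in\tW$, the object $j_{u,!}*j_{s,!}$ is an iterated extension of shifts of $j_{us,!}$ and $j_{u,!}$. By induction, $j_{u,!}*j_{x,!}$ has nonzero stalks only at points $uz$ with $z\le x$.

So there is a finite set $\Sigma\subset\tW_M^+$ such that, for all $\lambda\in\Lambda^+_{M,ab}$, the object $\cW_\lambda*K$ has nonzero stalks only on the orbits through $t^\lambda\Sigma$. It is an iterated extension of shifts of $j^P_{t^\lambda y,!}$, $y\in\Sigma$. For deep $\lambda$ the set $t^\lambda\Sigma$ is dominant, so $j^P_{t^\lambda y,!}\simeq\cW_\lambda*\Av_!\cW_y$. Now apply $\cW_{-\lambda}$.
\end{proof}

\begin{Lm}\label{Lm_perv}
For $y\in\tW_M^+$ and $\lambda\in\Lambda^+$, the object $\cW_\lambda*\oblv j^P_{y,*}$ is perverse.
\end{Lm}
\begin{proof}
It lies in perverse degrees $\ge0$, because $\cW_\lambda=j_{t^\lambda,!}$. The element $t^\lambda$ is minimal in $t^\lambda W_M$. So $j_{t^\lambda,!}*\IC_M$ is the shifted pullback of a standard sheaf on $G(F)/I_P$, and is perverse. By (\ref{eq:oblv}), our object is its convolution with $j_{w_0^My,*}$, hence lies in degrees $\le0$.
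\end{proof}

\begin{Lm}\label{Lm_nondom}
If $y\notin\tW_M^+$, then $\Av_!\cW_y\in{}^p\cK_P^{\le-1}$.
\end{Lm}
\begin{proof}
Pick $i\in\cI_M$ such that $\check\alpha_i$ is negative on $yA_0$. Let $Q\subset P$ be the corresponding minimal parabolic. The averaging $\cK_Q\to\cK_P$ is right t-exact, so we may assume $P=Q$.

For deep $\lambda\in\Lambda^+_{M,ab}$, the element $u=t^{-\lambda}y$ is antidominant. By (W3) and (\ref{eq:Av}),
$$
\Av_!\cW_y\simeq\cW_\lambda*\Av_!j_{u,*}\simeq\cW_\lambda*j^P_{s_iu,*}[1].
$$
We conclude by Lemma~\ref{Lm_perv}.
\end{proof}

\sssec{} Call a wall an $M$-wall if a root of $M$ is constant on it. Let $\tW_M\subset\tW$ be generated by the reflections in the $M$-walls. The next lemma is proved by folding galleries, in the spirit of \cite{Go}.

\begin{Lm}\label{Lm_fold}
The object $\oblv\Av_!\cW_y$ is an iterated extension of shifts of $\cW_z$ with $z\in\tW_My$.
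\end{Lm}
\begin{proof}
For a coset $c\in\tW_M\backslash\tW$ let $\cH(c)$ be the triangulated subcategory generated by $\cW_z$, $z\in c$. Fix $z$ and $s$. Let $j$ be the one of $j_{s,!},j_{s,*}$ that appears in the isomorphism $\cW_{zs}\simeq\cW_z*j$ of (W2). We claim that
$$
\cH(\tW_Mz)*j\subset\cH(\tW_Mzs).
$$
Let $z'\in\tW_Mz$. Suppose the wall between $zA_0$ and $zsA_0$ is not an $M$-wall. Since $W_M$ permutes the positive roots outside $M$, we have $z'\prec z's$ iff $z\prec zs$. So $\cW_{z'}*j\simeq\cW_{z's}$. Suppose now it is an $M$-wall. Then $\tW_Mzs=\tW_Mz$, and the claim holds because $j_{s,!}$ and $j_{s,*}$ agree modulo the unit object.

Applying the claim along a gallery from $1$ to $y$, we get $\cH(\tW_M)*\cW_y\subset\cH(\tW_My)$. Finally, $\IC_M$ is an iterated extension of shifts of $j_{v,!}=\cW_v$, $v\in W_M$. So it lies in $\cH(\tW_M)$, and we conclude by (\ref{eq:oblv}).
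\end{proof}

\ssec{The semi-infinite t-structure}\label{s:SI}

\sssec{} The $H$-orbits on $\tFl$ are indexed by $y\in\tW_M^+$. The standard object $\Delta^{\si}_y$ is the $!$-extension of $\omega[-\ell^{\si}(y)-\dim T]$ from the orbit through $y$. The $H$-orbits on $\Gr$ are indexed by $\nu\in\Lambda_M^+$, and the standard object $\Delta^\nu$ is the $!$-extension of $\omega[-\langle\nu,2\check\rho\rangle]$. In both cases, the connective part of the semi-infinite t-structure is generated by the standard objects under colimits and extensions.

\sssec{} For $Y=\Gr$ or $\tFl$, averaging gives Raskin's equivalence
\begin{equation}\label{eq:Raskin}
\Av_!^{U(P)(F)}:Shv(Y)^{I_P}\iso Shv(Y)^H.
\end{equation}
It commutes with the pullback along $\tFl\to\Gr$. For $\lambda\in\Lambda_{M,ab}$ it intertwines $\cW_\lambda*$ with the translation $t^\lambda[-\langle\lambda,2\check\rho\rangle]$. This is (\cite{DL}, 3.1.7 and 3.1.10) for $\Gr$. The same proof applies to $\tFl$ and to all coefficients, cf. \cite{RS}.

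Let $m\in Shv(\tFl)^I$ be the $\IC$-sheaf of $I/\mathring I$. For dominant $y$, the $I_P$-orbit through $y$ is a $P(\cO)$-orbit of dimension $\ell(y)+\dim T$. So (\ref{eq:Raskin}) sends $j^P_{y,!}*m$ to $\Delta^{\si}_y$. Translating, we get
\begin{equation}\label{eq:std}
\Av_!\cW_y*m\mapsto\Delta^{\si}_y\qquad\text{for all }y\in\tW_M^+.
\end{equation}
Similarly, for deep $\lambda\in\Lambda^+_{M,ab}$, the object $\Delta^\nu$ corresponds to $\cW_{-\lambda}$ applied to the standard sheaf of the $I_P$-orbit of $t^{\nu+\lambda}$ in $\Gr$.

\section{The rigidity theorem}

\ssec{Statement}

\sssec{}\label{s:O} Let $\cC$ be a $\on{DG}$-category acted on by $G(F)$. In case (Q) we allow strong actions in the sense of $D$-modules, with constructible sheaves acting through the Riemann--Hilbert correspondence.

Fix $\lambda_0\in\bX$ with $\lambda_0+\rho\in\phi(\overline{A_0})$. Set $\Omega=\tW\cdot\lambda_0$, and let $\Omega_M^+$ be its subset of $M$-dominant weights. Say that $m\in\cC^I$ \emph{has weight} $\lambda_0$ if the objects $j_{y,!}*m$ and $j_{y,*}*m$ depend up to isomorphism only on $y\cdot\lambda_0$, and
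\begin{equation}\label{eq:orth}
\RHom(j_{y,!}*m,\ j_{z,*}*m)\simeq
\begin{cases}e,& y\cdot\lambda_0=z\cdot\lambda_0,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}

Fix such an $m$. Let $\cD_P\subset\cC^{I_P}$ be the triangulated subcategory generated by the objects $K*m$, $K\in\cK_P$. The functors $\oblv$, $\Av_!$ and $\cW_\lambda*$ commute with $K\mapsto K*m$. For $\mu=y\cdot\lambda_0$ set
$$
\Delta^B_\mu=\cW_y*m,\qquad \Delta^P_\mu=\Av_!\Delta^B_\mu\quad(\mu\in\Omega_M^+).
$$
Translating $y$ into the dominant cone shows that these objects depend only on $\mu$.

\begin{Thm}\label{Thm_rigid}
Let $\Phi:\cD_B\iso D^b(\sO_{B,\Omega})$ be any triangulated equivalence with $\Phi(\Delta^B_\mu)\simeq Z^B_\mu$ for all $\mu\in\Omega$. Then for every $P$ there is an equivalence of $\on{DG}$-categories
$$
\Phi_P:\cD_P\iso D^b(\sO_{P,\Omega})
$$
with $\Phi_P(\Delta^P_\mu)\simeq Z^P_\mu$ for $\mu\in\Omega_M^+$. For $X\in\cD_P$ one has naturally $H^n\Phi_P(X)\simeq H^n\Phi(\oblv X)$ in $\sO_B$.
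\end{Thm}

\ssec{Structure of $\cD_P$}

\sssec{} If $y\cdot\lambda_0\in\Omega_M^+$, then $y\in\tW_M^+$. If $y\in\tW_M^+$ and $y\cdot\lambda_0\notin\Omega_M^+$, then $s_iy\cdot\lambda_0=y\cdot\lambda_0$ for some $i\in\cI_M$. In particular, every weight in $\Omega-\Omega_M^+$ is of the form $z\cdot\lambda_0$ with $z\notin\tW_M^+$.

For $\mu\in\Omega$ let $\ell(\mu)$ be the minimum of $\ell^{\si}(y)$ over those $y$ with $y\cdot\lambda_0=\mu$. It differs from $\langle\phi^{-1}\mu,2\check\rho\rangle$ by a bounded amount. So it is bounded below on the elements of $\Omega_M^+$ of a given height.

\begin{Lm}\label{Lm_D}
a) All $\RHom$'s in $\cD_P$ have finite-dimensional total cohomology. If $K\in{}^p\cK_P^{\le0}$ and $K'\in{}^p\cK_P^{\ge0}$, then $\Hom(K*m,K'*m[n])=0$ for $n<0$.

\noindent b) The objects $\Delta^P_\mu$, $\mu\in\Omega_M^+$, generate $\cD_P$.

\noindent c) One has $\RHom(\Delta^P_\mu,\Delta^P_\mu)\simeq e$. If $\nu\ne\mu$ and $\ell(\nu)\ge\ell(\mu)$, then $\RHom(\Delta^P_\nu,\Delta^P_\mu)=0$.

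\noindent d) Let $X,X'\in\cD_P$ satisfy $\Hom(\oblv X,\oblv X'[n])=0$ for $n<0$. Then for $n\le1$,
$$
\Hom(X,X'[n])\iso\Hom(\oblv X,\oblv X'[n]).
$$
\end{Lm}
\begin{proof}
a) Filter $K$ by shifts of the objects $j^P_{y,!}=\Av_!j_{y,!}$, and $\oblv K'$ by shifts of the $j_{z,*}$. Then use adjunction and (\ref{eq:orth}).

b) By Lemma~\ref{Lm_supp}, it suffices to show that $\Av_!\cW_y*m=0$ if $y\in\tW_M^+$ and $s_iy\cdot\lambda_0=y\cdot\lambda_0$ with $i\in\cI_M$. After a translation we may assume that $y$ is dominant. Then $j_{y,!}*m\simeq j_{s_iy,!}*m$. By (\ref{eq:Av}), our object is isomorphic to its shift by $1$. By a), it vanishes.

c) After a translation we may assume that every $z$ with $z\cdot\lambda_0\in\{\mu,\nu\}$ is dominant. Pick $y$ with $y\cdot\lambda_0=\mu$ and $\ell(y)=\ell(\mu)$, and $x$ with $x\cdot\lambda_0=\nu$. Then
$$
\RHom(\Delta^P_\nu,\Delta^P_\mu)\simeq\RHom(j_{x,!}*m,\ \oblv j^P_{y,!}*m).
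$$
The sheaf $\oblv j^P_{y,!}$ is an iterated extension of one copy of $j_{y,*}$ and of shifts of $j_{z,*}$ with $\ell(z)<\ell(y)$. If $\ell(\nu)\ge\ell(\mu)$, none of these $z$ satisfies $z\cdot\lambda_0=\nu$. Both claims follow from (\ref{eq:orth}).

d) The functor $\Av_!\oblv$ is convolution with a complex on $pt/I_P$ whose cohomology sheaves are the homology groups of $P/B$. So the fibre of $\Av_!\oblv X\to X$ is an iterated extension of objects $X[2i]$ with $i\ge1$.

If $\RHom(X,X')=0$, both sides vanish. Otherwise let $n_0$ be the lowest degree of $\RHom(X,X')$, which exists by a). The map in question is then bijective for $n\le n_0+1$. The hypothesis forces $n_0\ge0$.
\end{proof}

\ssec{Proof of Theorem~\ref{Thm_rigid}}\label{s:proof}

Set $\Psi=\Phi\circ\oblv:\cD_P\to D^b(\sO_{B,\Omega})$. By adjunction, for $\mu\in\Omega_M^+$,
\begin{equation}\label{eq:adj}
\RHom(\Delta^P_\mu,X)\simeq\RHom(Z^B_\mu,\Psi X).
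\end{equation}

\Step{1} Let $K\in\cH$ be perverse and $\eta\in\Lambda$. We claim that $\Phi(\cW_\eta*K*m)$ lies in degrees $\ge0$.

Indeed, every nonzero object of $\sO_{B,\Omega}$ receives a nonzero map from some $Z^B_\nu$, $\nu\in\Omega$. So it suffices to show that $\Hom(\cW_z*m,\cW_\eta*K*m[n])=0$ for $n<0$ and all $z$. This holds by Lemma~\ref{Lm_D} a), since $\cW_{-\eta}*\cW_z$ is perverse.

Now let $K=\oblv j^P_{y,*}$ with $y\in\tW_M^+$. By Lemma~\ref{Lm_perv}, and Lemma~\ref{Lm_supp} applied to $B$, the object $\cW_\eta*K$ is an iterated extension of objects $\cW_z[n]$ with $n\ge0$. So its image also lies in degrees $\le0$. Using (\ref{eq:filt}) and (\ref{eq:K}), we conclude that
\begin{equation}\label{eq:module}
\begin{gathered}
\Phi(\cW_\eta*\oblv j^P_{y,*}*m)\ \text{ is a module, with character}\\
\sum_{v\in W_M}(-1)^{\ell(v)}\ch Z^B_{t^\eta vy\cdot\lambda_0}.
\end{gathered}
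\end{equation}

\Step{2} Let $\cD_P^a\subset\cD_P$ be generated by the $\Delta^P_\mu$ of height $a$. Call $V\in\sO_B$ \emph{induced from height $a$} if all its weights have height $\le a$ and $\ind V^a\to V$ is an isomorphism. Since $V\mapsto\ind V^a$ is exact, such modules are stable under kernels, cokernels and extensions. They include the $Z^B_\nu$ with $\hgt(\nu)=a$.

The height is constant on $\tW_M$-orbits. So Lemma~\ref{Lm_fold} shows that for $X\in\cD_P^a$ all the modules $H^n\Psi X$ are induced from height $a$. By (\ref{eq:adj}) and Section~\ref{s:Kempf}, $\RHom(\cD_P^a,\cD_P^b)=0$ for $a>b$. By Lemma~\ref{Lm_D} b), every object of $\cD_P$ therefore has a finite filtration with subquotients in the categories $\cD_P^a$, the larger values of $a$ coming first.

\Step{3} Fix $\mu=y\cdot\lambda_0\in\Omega_M^+$ and set $a=\hgt(\mu)$. The set $\Xi$ of $\nu\in\Omega_M^+$ of height $a$ with $\nu\le\mu$ is finite. Pick $\lambda\in\Lambda^+_{M,ab}$ such that $t^\lambda z$ is dominant whenever $z\cdot\lambda_0\in\Xi$. Set
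$$
X=\cW_{-\lambda}*j^P_{t^\lambda y,*}*m,\qquad N=\Psi X.
$$
By (\ref{eq:module}) and Weyl's character formula, $N$ is a module with the same character as $Z^P_\mu$. In particular, its weights are $\le\mu$, and $N^a$ has the character of $V_\mu$. We claim that $N^a\simeq V_\mu^\vee$.

Let first $\nu=z\cdot\lambda_0\in\Xi$. Then
$$
\RHom(\Delta^P_\nu,X)\simeq\RHom(j_{t^\lambda z,!}*m,\ \oblv j^P_{t^\lambda y,*}*m).
$$
We compute this by (\ref{eq:filt}) and (\ref{eq:orth}), noting that $v\cdot\mu$ is not $M$-dominant for $1\ne v\in W_M$. The result is $e$ if $\nu=\mu$ and $0$ otherwise. If $\nu\not\le\mu$, the left-hand side vanishes by (\ref{eq:adj}). Thus, for all $\nu\in\Omega_M^+$ of height $\ge a$,
\begin{equation}\label{eq:dual}
\RHom(\Delta^P_\nu,X)\simeq\begin{cases}e,&\nu=\mu,\\0,&\nu\neq\mu.\end{cases}
\end{equation}

Let now $\nu\in\Omega-\Omega_M^+$, and write $\nu=z\cdot\lambda_0$ with $z\notin\tW_M^+$. By Lemmas~\ref{Lm_nondom} and \ref{Lm_D} a),
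$$
\Hom(Z^B_\nu,N)\simeq\Hom(\Av_!\cW_{t^\lambda z}*m,\ j^P_{t^\lambda y,*}*m)=0.
$$
For $\nu\notin\Omega$ this $\Hom$ vanishes by linkage.

Since $a$ is the top height of $N$, a highest weight vector of weight $\nu$ in the $\fU_B(\bM)$-module $N^a$ gives a nonzero map $Z^B_\nu\to N$. So all of them have weight $\mu$. The claim follows from Lemma~\ref{Lm_Weyl}.

\Step{4} By (\ref{eq:dual}), the filtration of Step 2 on $X$ has no subquotient of height $>a$. So there is a fibre sequence
$$
Y_\mu\to X\to C
$$
with $Y_\mu\in\cD_P^a$ and $C$ filtered by objects of the categories $\cD_P^b$, $b<a$. The cohomology of $\Psi C$ vanishes in height $a$, and that of $\Psi Y_\mu$ is induced from height $a$. By Step 3,
\begin{equation}\label{eq:Y}
\Psi Y_\mu\simeq\ind V_\mu^\vee.
\end{equation}

We claim that the objects $Y_\mu$ generate $\cD_P$. By Lemma~\ref{Lm_D} c), $Y_\mu$ has a finite filtration with subquotients $E_\nu\otimes\Delta^P_\nu$, where $\hgt(\nu)=a$ and the $E_\nu$ are complexes of vector spaces. It is ordered by decreasing $\ell(\nu)$. If $\ell(\nu)$ is maximal subject to $E_\nu\ne0$, then
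$$
E_\nu\simeq\RHom(\Delta^P_\nu,Y_\mu)\simeq\RHom(\Delta^P_\nu,X).
$$
By (\ref{eq:dual}), $\nu=\mu$ and $E_\mu\simeq e$. So $Y_\mu$ is an iterated extension of $\Delta^P_\mu$ and of shifts of $\Delta^P_\nu$ with $\hgt(\nu)=a$ and $\ell(\nu)<\ell(\mu)$. Since $\ell$ is bounded below on these weights, the claim follows by induction.

\Step{5} Let $\cA\subset\cD_P$ be the full subcategory of those $X$ for which $\Psi X$ lies in degree $0$. By Lemma~\ref{Lm_D} d), $\cA$ has no negative $\Hom$'s. Moreover, $\Psi:\cA\to\sO_{B,\Omega}$ is fully faithful and bijective on $\Ext^1$. So its essential image $\cJ$ has the two-out-of-three property, and every short exact sequence with terms in $\cJ$ lifts to a fibre sequence in $\cD_P$.

Consider the class of modules in $\sO_P$ whose projection to $\sO_{P,\Omega}$ lies in $\cJ$. It has the two-out-of-three property, and by (\ref{eq:Y}) it contains every $\ind V_\mu^\vee$. By Lemma~\ref{Lm_gen} ii), $\sO_{P,\Omega}\subset\cJ$. Conversely, the $Y_\mu$ generate $\cD_P$. So by Lemma~\ref{Lm_Serre}, all the modules $H^n\Psi X$ with $X\in\cD_P$ lie in $\sO_{P,\Omega}$. Thus
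$$
\Psi:\cA\iso\sO_{P,\Omega}.
$$
We see that $\cA$ is an admissible abelian subcategory, stable under extensions, which generates $\cD_P$. By (\cite{BBD}, 1.3.13--1.3.14), it is the heart of a bounded t-structure. The functor $\Psi$ is t-exact and conservative for this t-structure.

\Step{6} Let $\mu\in\Omega_M^+$. By (\ref{eq:adj}), $\Delta^P_\mu$ is connective. For deep $\lambda\in\Lambda^+_{M,ab}$ it is of the form $\cW_{-\lambda}*j^P_{u,!}*m$, so it is coconnective by Step 1. Hence $\Delta^P_\mu\in\cA$. By (\ref{eq:adj}) and (\ref{eq:Kempf}) with $n=0$, the modules $\Psi\Delta^P_\mu$ and $Z^P_\mu$ corepresent the same functor on $\sO_{P,\Omega}$. So they are isomorphic.

Consider the realization functor of $\on{DG}$-categories
$$
\on{real}:D^b(\sO_{P,\Omega})\simeq D^b(\cA)\to\cD_P.
$$
For $V\in\sO_{P,\Omega}$ it gives maps
$$
\Ext^n_{\sO_P}(Z^P_\mu,V)\to\Hom(\Delta^P_\mu,\on{real}(V)[n])\overset{(\ref{eq:adj})}{\simeq}\Ext^n_{\sO_B}(Z^B_\mu,V).
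$$
They form a morphism of $\delta$-functors in $V$, which agrees with (\ref{eq:Kempf}) for $n=0$. Every class in the source with $n>0$ is killed by some monomorphism $V\to V'$. So the two morphisms agree for all $n$, and the first arrow is bijective.

The $Z^P_\mu$ generate $D^b(\sO_{P,\Omega})$ by Lemma~\ref{Lm_gen}, so $\on{real}$ is fully faithful. It is essentially surjective, because $\cA$ generates $\cD_P$. Let $\Phi_P$ be its inverse. The last assertion of the theorem follows from the t-exactness of $\Psi$. \qed

\section{Proofs of the main theorems}

\ssec{The quantum case}\label{s:Q}

\sssec{} Take $\cC=\KM$. As $\kappa$ is integral, untwisted sheaves act on it. Let $\MM_\mu$ and $\MM_\mu^\vee$ be the affine Verma and dual Verma modules. We use the following results.
\begin{itemize}
\item[(a)] If $\lambda_0+\rho\in\phi(\overline{A_0})$, then $j_{y,!}*\MM_{\lambda_0}\simeq\MM_{y\cdot\lambda_0}$ and $j_{y,*}*\MM_{\lambda_0}\simeq\MM^\vee_{y\cdot\lambda_0}$ (\cite{KT}, Theorem~3.4.1).
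\item[(b)] One has $\cW_\lambda*\WW_\mu\simeq\WW_{\mu+\phi(\lambda)}$, and $\WW_\mu\simeq\MM_\mu$ for dominant $\mu$ (\cite{G2}, Sections~2--3).
\item[(c)] There is an equivalence $\KM^I\iso\cR_B$ sending $\WW_\mu$ to $Z^B_\mu$. This is the main theorem of \cite{CF}, conjectured in \cite{G2}.\footnote{In \cite{CF} the standard objects are matched at positive level, and the negative level is obtained by duality. On the quantum side, duality permutes the Verma modules up to a shift (\cite{G2}, Section~8).}
\item[(d)] For the regular weight $\lambda_0=-2\rho$, global sections give an $\cH$-linear fully faithful functor $Shv(\tFl)^I\to\KM^I$ sending the $\IC$-sheaf of $I/\mathring I$ to $\MM_{\lambda_0}$ (\cite{KT}; \cite{DR}, Theorem~6.1.5).
\end{itemize}

\sssec{Proof of Theorem~\ref{Thm_KL}} In $\KM^I$, the complex $\RHom(\MM_\mu,\MM^\vee_\nu)$ is $e$ for $\mu=\nu$ and $0$ otherwise. So by (a), $m=\MM_{\lambda_0}$ has weight $\lambda_0$ in the sense of Section~\ref{s:O}. Write $\cD_{P,\Omega}$ for the resulting categories.

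They are mutually orthogonal as $\Omega$ varies, and they consist of compact objects. Together they generate $\KM^{I_P}$, because they contain the parahoric Verma modules $\Av_!\MM_\mu$.

For $\mu=y\cdot\lambda_0$ and deep $\lambda\in\Lambda^+$, (a) and (b) give
$$
\cW_\lambda*\WW_\mu\simeq\MM_{\mu+\phi(\lambda)}\simeq j_{t^\lambda y,!}*m\simeq\cW_\lambda*\Delta^B_\mu.
$$
So $\Delta^B_\mu\simeq\WW_\mu$. By (c) and Lemma~\ref{Lm_gen} i), we get $\bigoplus_\Omega\cD_{B,\Omega}\iso D^b(\sO_B)$. This gives the block decomposition of $\sO_B$, and the hypothesis of Theorem~\ref{Thm_rigid} for every $\Omega$. Now take the sum of the equivalences $\Phi_P$ and pass to ind-completions.

For $P=G$ and dominant $\mu$, the object $\Av_!\WW_\mu\simeq\Av_!\MM_\mu$ is the affine Weyl module. On both sides the Weyl modules generate the connective part, so the equivalence is t-exact. \qed

\ssec{The enhanced affine flag variety}

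\sssec{} From now on $\cC=Shv(\tFl)$, $\lambda_0=-2\rho$, and $m$ is the $\IC$-sheaf of $I/\mathring I$. The stabilizers of points of $\tFl$ in $I_P$ are connected and prounipotent. So $m$ has weight $\lambda_0$, and $Shv(\tFl)^{I_P}=\Ind\cD_P$.

\begin{Pp}\label{Pp_Borel}
In both cases there is an equivalence $\Phi:\cD_B\iso D^b(\sO_{B,\circ})$ with $\Phi(\Delta^B_\mu)\simeq Z^B_\mu$.
\end{Pp}
\begin{proof}
In case (Q), compose the functor (d) with the equivalence (c).

Consider case (M). Let $U_0$ be the quotient of $U(\Lie\bG)$ by the trivial Harish-Chandra character. Let $\mathsf{HC}$ be the category of Harish-Chandra bimodules on which this center acts by the trivial character on the right and by the generalized trivial character on the left. For a simple reflection $s$, let $\Theta_s$ be the wall-crossing functor and $\widehat T_s$ the free-monodromic tilting sheaf.\footnote{We label the functors $\Theta_s$ by the walls of the alcove of $-2\rho$. Labelling by the alcove of $0$ differs by a diagram automorphism, which is induced by an automorphism of $G$.} We use two results.
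\begin{itemize}
\item The constructible category of $\mathring I$-equivariant sheaves on the affine flag variety of the adjoint group of $G$ is equivalent to $D^b(\mathsf{HC})$. The equivalence sends the skyscraper sheaf at the base point to $U_0$, and convolution with $\widehat T_s$ to $\Theta_s$ (\cite{BR}, 1.2--1.4).
\item The functor $\mathcal B\mapsto\mathcal B\otimes^L_{U_0}Z^B_{-2\rho}$ is an equivalence from $D^b(\mathsf{HC})$ onto the summand of $D^b(\sO_B)$ with generalized trivial central character (\cite{Lo1}, Proposition~6.3). It commutes with $\Theta_s$.
\end{itemize}
Inversion in $G(F)$ identifies $\cD_B$ with the part of the first category supported on the neutral component. So we get a fully faithful functor $\Phi:\cD_B\to D^b(\sO_B)$ with
$$
\Phi(m)\simeq Z^B_{-2\rho},\qquad \Phi(X*\widehat T_s)\simeq\Theta_s\Phi(X).
$$

Write $\Delta_y$ and $Z_y$ for $\Delta^B_{y\cdot\lambda_0}$ and $Z^B_{y\cdot\lambda_0}$. Let $y\prec ys$. Then $\Delta_{ys}*\widehat T_s\simeq\Delta_y*\widehat T_s$, and there is a fibre sequence
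$$
\Delta_{ys}\to\Delta_y*\widehat T_s\to\Delta_y
$$
in which both maps are nonzero. Indeed, after a translation both $y$ and $ys$ are dominant, and this is the usual exact sequence of perverse sheaves.

On the other side, translation onto the $s$-wall sends $Z_y$ and $Z_{ys}$ to the same Verma module (as in \cite{J}, II.7). So $\Theta_sZ_{ys}\simeq\Theta_sZ_y$, and there is an exact sequence
$$
0\to Z_{ys}\to\Theta_sZ_y\to Z_y\to0.
$$
By adjunction, $\Hom(\Theta_sZ_y,Z_y)$ and $\Hom(Z_{ys},\Theta_sZ_y)$ are one-dimensional. It follows that $\Phi(\Delta_y)\simeq Z_y$ iff $\Phi(\Delta_{ys})\simeq Z_{ys}$.

The isomorphism holds for $y=1$, hence for all $y$. By Lemmas~\ref{Lm_D} b) and \ref{Lm_gen} i), the image of $\Phi$ is $D^b(\sO_{B,\circ})$.
\end{proof}

\sssec{Proof of Theorem~\ref{Thm_main} i) and ii)} Apply Theorem~\ref{Thm_rigid} to Proposition~\ref{Pp_Borel}, pass to ind-completions, and compose with (\ref{eq:Raskin}). We get an equivalence $Shv(\tFl)^H\iso\cR_{P,\circ}$. By (\ref{eq:std}), it sends $\Delta^{\si}_y$ to $Z^P_{y\cdot(-2\rho)}$. These objects generate the connective parts of the two t-structures (Sections~\ref{s:tstr} and \ref{s:SI}), so the equivalence is t-exact.

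Part ii) follows from the last assertion of Theorem~\ref{Thm_rigid}, applied to $P$ and $P'$, together with Lemma~\ref{Lm_Serre}. \qed

\ssec{The affine Grassmannian and Frobenius}

\sssec{}\label{s:Frob} The Frobenius pullback identifies $\Rep(\check P)$ with the category of those modules in $\Ind\sO_P$ whose weights lie in $\phi(\Lambda)$. Indeed, on such a module $E_i^{(n)}$ and $F_i^{(n)}$ vanish unless $\ell_i$ divides $n$. So $\fN$ acts through its augmentation, and $\sU(\bP)$ acts through the Frobenius map. In case (Q) see (\cite{Lu}, 33.2 and 35.1).

\sssec{Proof of Theorem~\ref{Thm_main} iii)} Using (\ref{eq:Raskin}), we work with $I_P$-equivariant sheaves. Let $\pi^\dagger$ be the pullback along $\tFl\to\Gr$, shifted so as to preserve the usual perversity. Let $\pi_\dagger$ be its left adjoint.

\Step{1} We show that $\pi^\dagger$ is t-exact. Let $\nu\in\Lambda_M^+$. The preimage of the orbit of $t^\nu$ is stratified by the orbits through $y\in\tW_M^+\cap W_Mt^\nu W$. After a deep translation these $y$ are dominant, and the open stratum is that of $t^\nu w_0$. One has $t^\nu w_0\cdot\lambda_0=\phi(\nu)$, and the other $y$ give weights $<\phi(\nu)$. So there is a fibre sequence
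\begin{equation}\label{eq:pull}
\Delta^P_{\phi(\nu)}\to\pi^\dagger\Delta^\nu\to C,
\end{equation}
where $C$ is an iterated extension of objects $\Delta^P_\mu[n]$ with $n\ge1$ and $\mu<\phi(\nu)$. Hence $\pi^\dagger$ is right t-exact.

After a deep translation, $\pi_\dagger\Delta^P_\mu$ is the $!$-extension of a complex in perverse degrees $\le0$ on the orbit of a dominant coweight. So it is an iterated extension of objects $\Delta^\nu[n]$ with $n\ge0$. Hence $\pi_\dagger$ is right t-exact, and $\pi^\dagger$ is left t-exact.

\Step{2} The fibres of $\tFl\to\Gr$ have the homology of $G$, which vanishes in degrees $1$ and $2$. By the projection formula, the fibre of $\pi_\dagger\pi^\dagger X\to X$ is an iterated extension of objects $X[i]$ with $i\ge3$. So on the hearts $\pi^\dagger$ is fully faithful and bijective on $\Ext^1$. Its essential image $\cJ\subset\Ind\sO_{P,\circ}$ is therefore stable under kernels, cokernels, extensions and filtered colimits.

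\Step{3} We show that $\cJ\subset\Rep(\check P)$. The constructible objects of $Shv(\Gr)^I$ are generated by $\cW_\eta*\delta_1$, $\eta\in\Lambda$, because the $\cW_y$ generate $\cH$. One has
$$
\pi^\dagger(\cW_\eta*\delta_1)\simeq\cW_\eta*\oblv j^G_{w_0,*}*m.
$$
By (\ref{eq:module}) for the parabolic $G$, the image of this object under $\Phi$ is a module with character
$$
\sum_{w\in W}(-1)^{\ell(w)}\ch Z^B_{\phi(\eta)+w\cdot0}.
$$
By Weyl's denominator formula, it is one-dimensional of weight $\phi(\eta)$.

So all the cohomology modules of $\Phi_P\pi^\dagger\Delta^\nu$ have weights in $\phi(\Lambda)$. This property is preserved by colimits and extensions, so it holds for all connective objects. Now apply Section~\ref{s:Frob}.

\Step{4} It remains to show that $\cJ$ contains the simple $\check P$-module $L_\nu$ of highest weight $\nu$, for each $\nu\in\Lambda_M^+$. The module $Q_\nu=H^0\Phi_P\pi^\dagger\Delta^\nu$ lies in $\cJ$. By (\ref{eq:pull}), it is a quotient of $Z^P_{\phi(\nu)}$ by a submodule with weights $<\phi(\nu)$. By Step 3, $\fN$ acts on it through the augmentation.

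So $Q_\nu$ is a nonzero $\check M$-module generated by a highest weight vector of weight $\nu$. The kernel of $Q_\nu\to L_\nu$ has composition factors $L_{\nu'}$ with $\nu'$ below $\nu$ in the dominance order of $\check M$. By induction and Step 2, this kernel lies in $\cJ$. Hence so does $L_\nu$. Theorem~\ref{Thm_main} is proved. \qed

\end{document}
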